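\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Optimal interior Hessian estimates]{Interior Hessian estimates for Hessian quotient equations with optimal right-hand sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior Hessian estimates for all admissible solutions of $\frac{\sigma_k}{\sigma_l}(D^2u)=f(x,u)$, $k-l\in\{1,2\}$, in every dimension, when $f$ is positive and Lipschitz. No convexity or semiconvexity is assumed, the bound is an explicit exponential, and viscosity solutions are covered. For $l\geq1$ we also determine exactly which moduli of continuity $\omega$ of $f$ give interior $C^{1,1}$ regularity: those for which $\rho'=\rho/q+\omega(\rho)$ has no nontrivial solution with $\rho(0)=\rho'(0)=0$. For the usual moduli this is Osgood's condition. The proof combines a three-point maximum principle with an algebraic comparison lemma.
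\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $u$ solve the Hessian quotient equation
\begin{equation}\label{eq}
\frac{\sigma_k}{\sigma_l}(D^2u)=f(x,u)>0
\end{equation}
in a domain of $\mathbb R^n$, on the admissible branch $\lambda(D^2u)\in\Gamma_k$. We ask when $D^2u$ is bounded in the interior in terms of $\sup|u|$ and $f$ alone. For $1\leq l<k\leq n$ we give a complete answer, in terms of $k-l$ and the modulus of continuity of $f$.

The question was first studied for $l=0$. Heinz \cite{Heinz} proved the estimate for $n=k=2$, while the examples of Pogorelov \cite{Pog} and Urbas \cite{Urbas} rule it out for $k\geq3$. The equation $\sigma_2=1$ was settled by Warren and Yuan \cite{WY} for $n=3$, by Shankar and Yuan \cite{SY} for $n=4$, and by Li and Wu \cite{LW2} for all $n$. Chen, Zhou and Zhu \cite{CZZ} then treated $\sigma_2=f$ with H\"older $f$. Hung, Liu and Trudinger \cite{HLT} reached Dini continuous $f$ by a three-point maximum principle.

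For $l\geq1$, Lu \cite{Lu} found singular solutions whenever $k-l\geq3$, and proved the estimate for $k=n$, $k-l\leq2$. For general $k$ with $k-l\leq2$, convex solutions were treated in \cite{LT,Tsai,LW1}. After work of Jiao and Sui \cite{JS} for $k=2$ and of Mei and Yan \cite{MY} for $k=3$, Dong and Zhang \cite{DZ} obtained the estimate for semiconvex solutions with $f\in C^2$. Their two hypotheses have since been weakened separately, in special cases. For $f\equiv1$, semiconvexity was removed by Wu \cite{Wu} when $2k>n$, and by Qiu and Yan \cite{QY} and Li and Wu \cite{LW3} in general. For semiconvex solutions of $\sigma_2/\sigma_1=f(x)$, Ji and Liang \cite{JL} obtained an estimate depending on the Lipschitz norm of $f$, and showed that H\"older continuity is not enough. Lipschitz data had been treated earlier by Zhou \cite{Zhou} for $\sigma_3/\sigma_1$ in dimensions three and four.

Here we remove semiconvexity and reduce the regularity of $f$ to its exact threshold, for all $n$ and $k$. Write
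\[
F=\Big(\frac{\sigma_k}{\sigma_l}\Big)^{\frac1{k-l}},\qquad c_0=\frac1{k(n-k+1)},\qquad s^+=\max\{s,0\}.
\]
We use $\Gamma_k$ also for the symmetric matrices with eigenvalues in $\Gamma_k$. The restriction $k-l\leq2$ enters our estimates through the following lemma, which measures what is gained by raising one diagonal entry of an admissible matrix.

\begin{lem}\label{key}
Let $2\leq k\leq n$ and $l\in\{k-1,k-2\}$. Let $A\in\Gamma_k$, let $X$ be a symmetric matrix of size $n-1$, and let $a\leq b$, $h>0$, $\delta\geq0$. Suppose that
\[
\diag(a,X)\in\Gamma_k,\qquad F(\diag(a,X))\geq h,\qquad \diag(b,X)\leq A+\delta I.
\]
Then
\begin{equation}\label{key eq}
c_0\int_a^b\frac{h^2\,ds}{(h+s^+)^2}\leq\delta+\frac{(F(A)-h)^+}{F(I)}.
\end{equation}
\end{lem}

Lemma \ref{key} is an integrated form of an ellipticity bound that appears in \cite{Wu,QY,LW3}. We include a short proof of that bound, using the lifting of the eigenvalue vector from \cite{DZ}.

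We apply the lemma at a maximum of a penalized form of Korevaar's concavity function \cite{Kor}, in the spirit of Ishii and Lions \cite{IL}. The use of a localized three-point maximum principle for interior Hessian estimates is due to Hung, Liu and Trudinger \cite{HLT}, in the setting of the quadratic Hessian and Monge--Amp\`ere equations. The difficulty particular to $l\geq1$ is that $F$ has a finite limit as one eigenvalue tends to infinity. For large $a$ the gain in \eqref{key eq} is only of order $1/a-1/b$, and it has to absorb the full oscillation of $f$. This leads to a nonlinear differential equation for the barrier, and to a threshold quite different from Dini's.

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. We normalize the data as follows: $M\geq1$, $|u|\leq M$ in $B_5$, and on $B_5\times[-M,M]$,
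\begin{equation}\label{data}
0<f_0\leq f\leq f_1,\qquad |f(x,z)-f(\bar x,\bar z)|\leq N\,\omega\Big(|x-\bar x|+\frac{|z-\bar z|}{M}\Big).
\end{equation}
Viscosity solutions are defined in Section \ref{sec:2}. They include all admissible $C^2$ solutions.

\begin{thm}\label{thm lip}
Let $2\leq k\leq n$ and $l\in\{k-1,k-2\}$. Let $u$ be a viscosity solution of \eqref{eq} in $B_5$ with $|u|\leq M$, and let $f$ satisfy \eqref{data} with $\omega(r)=r$. Then $u\in C^{2,\alpha}_{\rm loc}(B_5)$ for every $\alpha\in(0,1)$, and
\begin{equation}\label{explicit}
\sup_{B_1}|D^2u|\leq\exp\big(CM(M+N)\big),\qquad C=C(n,f_0,f_1).
\end{equation}
\end{thm}

The exact threshold for $f$ is given by the following uniqueness condition.
\begin{itemize}
\item[(U)] If $\rho\geq0$ solves $\rho'(q)=\dfrac{\rho(q)}{q}+\omega(\rho(q))$ on an interval $(0,q_1)$ and $\rho(q)=o(q)$ as $q\to0$, then $\rho\equiv0$.
\end{itemize}
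The right-hand side is the sum of the comparison functions in the uniqueness theorems of Nagumo and Osgood for ordinary differential equations.

\begin{thm}\label{thm main}
Let $1\leq l<k\leq n$ and let $\omega$ be a modulus. The following are equivalent.
\begin{itemize}
\item[(a)] For every open $\Omega\subset\mathbb R^n$ and every positive $f\in C^{0,\omega}_{\rm loc}(\Omega\times\mathbb R)$, all viscosity solutions of \eqref{eq} in $\Omega$ belong to $C^{1,1}_{\rm loc}(\Omega)$.
\item[(b)] $k-l\leq2$ and $\omega$ satisfies {\rm(U)}.
\end{itemize}
If {\rm(b)} and \eqref{data} hold, every viscosity solution in $B_5$ with $|u|\leq M$ satisfies
\begin{equation}\label{general}
\|D^2u\|_{L^\infty(B_1)}\leq C(n,f_0,f_1,M,N,\omega).
\end{equation}
If {\rm(U)} fails, then {\rm(a)} fails even for convex solutions with $f=f(x)$.
\end{thm}

\begin{rem}
Condition (U) implies Osgood's condition $\int_0^1dr/\omega(r)=\infty$. The two are equivalent when $\int_0^r\omega(s)\,ds/s\leq C\omega(r)$; see Lemma \ref{osgood}. Thus, for $\omega(r)=r\log^\gamma(1/r)$ near $0$ with $\gamma\geq0$, the estimate holds precisely when $\gamma\leq1$. The necessity of $k-l\leq2$ in Theorem \ref{thm main} is the result of Lu \cite{Lu} quoted above.
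\end{rem}

\begin{rem}\label{rem sharp}
For $l\geq1$, no bound better than $\exp(cMN)$ is possible; see Section \ref{sec:5}. So the exponent in \eqref{explicit} is optimal, up to the value of $C$, when $N\geq M$. We do not determine the optimal exponent when $N$ is much smaller than $M$, for instance when $f$ is constant.
\end{rem}

Section \ref{sec:2} contains the proof of Lemma \ref{key} and some facts on viscosity solutions and moduli. Section \ref{sec:3} contains the two maximum principle arguments. The estimates are deduced in Section \ref{sec:4}, and the counterexamples are constructed in Section \ref{sec:5}.

\section{Preliminaries}\label{sec:2}

Until Section \ref{sec:5} we assume that $2\leq k\leq n$ and $l\in\{k-1,k-2\}$.

\subsection{Symmetric functions}
We set $\sigma_0=1$ and $\sigma_j=0$ for $j<0$, and
\[
\Gamma_k=\{\lambda\in\mathbb R^n:\sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\}.
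\]
The vector $\lambda$ with its $i$th entry deleted is denoted by $(\lambda|i)$. The following facts are standard and hold for all $0\leq l<k\leq n$; see \cite{CNS,Tru}.
\begin{enumerate}
\item $\Gamma_k$ is an open convex cone of matrices. On it, $F$ is smooth, positive, concave and homogeneous of degree one, and $F\to0$ at $\partial\Gamma_k$.
\item If $A\in\Gamma_k$ and $B\geq A+sI$ with $s\geq0$, then $B\in\Gamma_k$ and $F(B)\geq F(A)+sF(I)$.
\item If $\lambda\in\Gamma_k$, then $\sigma_j(\lambda|i)>0$ for $0\leq j\leq k-1$.
\item (Newton) $\sigma_k\sigma_{k-2}\leq\frac{k-1}{k}\sigma_{k-1}^2$ on all of $\mathbb R^n$.
\end{enumerate}

Let $B'$ denote the matrix $B$ with its first row and column deleted. The average of $B$ and its conjugate by the reflection $x_1\mapsto-x_1$ is $\diag(B_{11},B')$. Hence (1) and (2) give
\begin{equation}\label{pinch}
B\in\Gamma_k,\ a\geq B_{11}\quad\Longrightarrow\quad \diag(a,B')\in\Gamma_k,\quad F(\diag(a,B'))\geq F(B).
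\end{equation}

\begin{lem}[cf.\ \cite{Wu,QY,LW3}]\label{ell}
If $\lambda\in\Gamma_k$ and $F(\lambda)=1$, then the derivatives $F_i=\partial F/\partial\lambda_i$ satisfy
\[
F_i\geq\frac{c_0}{(1+\lambda_i^+)^2}\sum_{j=1}^nF_j,\qquad 1\leq i\leq n.
\]
\end{lem}

\begin{proof}
Let $P=\sigma_k-\sigma_l$. At $\lambda$ we have $P=0$ and $P_j=(k-l)\sigma_lF_j$, so it suffices to prove the inequality for $P$. Put $\theta=k-l-1\in\{0,1\}$, fix $i$, and let
\[
t_j=\sigma_j\big((\lambda|i),\theta\big)=\sigma_j(\lambda|i)+\theta\sigma_{j-1}(\lambda|i).
\]
By (3), $t_{k-1}$ and $t_{k-2}$ are positive. Since $t_j-t_{j-1}=\sigma_j(\lambda|i)-\sigma_{j-k+l}(\lambda|i)$, we have
\[
P_i=t_{k-1}-t_{k-2},\qquad 0=P=\lambda_iP_i+t_k-t_{k-1}.
\]
Set $S=\sigma_{k-1}(\lambda)+\theta\sigma_{k-2}(\lambda)=t_{k-1}+\lambda_it_{k-2}>0$. These identities and (4) give
\[
P_iS=t_{k-1}(t_{k-1}-t_{k-2})+t_{k-2}(t_{k-1}-t_k)=t_{k-1}^2-t_kt_{k-2}\geq\frac{t_{k-1}^2}{k}.
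\]
In particular $P_i>0$, that is, $t_{k-2}<t_{k-1}$. Therefore $S\leq(1+\lambda_i^+)t_{k-1}$, and
\[
P_i\geq\frac{S}{k(1+\lambda_i^+)^2}.
\]
Finally, $\sum_jP_j\leq(n-k+1)\sigma_{k-1}(\lambda)\leq(n-k+1)S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
By homogeneity and rotation invariance we may assume that $h=1$ and that $X$ is diagonal. Fix $s\in\mathbb R$. By (1) and (2), the function $g\mapsto F(\diag(s,X)-gI)$ is defined on an open half-line, where it decreases from $+\infty$ to $0$ with derivative at most $-F(I)$. So it equals $1$ at a unique point $g(s)$, which depends smoothly on $s$. By Lemma \ref{ell},
\[
g'(s)=\frac{F_1}{\sum_jF_j}\geq\frac{c_0}{\big(1+(s-g(s))^+\big)^2}>0.
\]
The hypothesis gives $g(a)\geq0$. Hence $g\geq0$ on $[a,b]$, and
\[
g(b)\geq c_0\int_a^b\frac{ds}{(1+s^+)^2}.
\]
If $g(b)\leq\delta$, we are done. Otherwise we apply (2) to
\[
A\geq\big(\diag(b,X)-g(b)I\big)+(g(b)-\delta)I
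\]
and obtain $F(A)\geq1+(g(b)-\delta)F(I)$. This again gives \eqref{key eq}.
\end{proof}

\subsection{Viscosity solutions}
Let $\psi$ be positive and continuous. A continuous function $u$ is a \emph{viscosity solution} of $F(D^2u)=\psi$ if the following holds for every point $x$ and every $C^2$ function $\varphi$ with $D^2\varphi(x)\in\Gamma_k$. If $u-\varphi$ has a local maximum at $x$, then $F(D^2\varphi(x))\geq\psi(x)$. If it has a local minimum at $x$, then $F(D^2\varphi(x))\leq\psi(x)$. For \eqref{eq} we use this definition with $\psi(x)=f(x,u(x))^{1/(k-l)}$.

\begin{lem}\label{approx}
Let $u$ be a viscosity solution of $F(D^2u)=\psi$ in $B_5$, and let $\psi^\varepsilon$ be the standard mollification of $\psi$. There are admissible $u^\varepsilon\in C^3(\bar B_4)$ with $F(D^2u^\varepsilon)=\psi^\varepsilon$ such that $u^\varepsilon\to u$ uniformly on $\bar B_4$ as $\varepsilon\to0$.
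\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{Tru}, the Dirichlet problem for $\sigma_k/\sigma_l$ on a ball, with smooth positive right-hand side and smooth boundary values, has an admissible solution that is $C^3$ up to the boundary. Let $u^\varepsilon$ solve $F(D^2u^\varepsilon)=\psi^\varepsilon$ in $B_4$, with the mollification of $u$ as boundary values.

Fix $\delta\in(0,1)$. For small $\varepsilon$ we have $(1-\delta)\psi^\varepsilon<\psi<(1+\delta)\psi^\varepsilon$ on $\bar B_4$. By the definition of viscosity solution, $u-(1-\delta)u^\varepsilon$ has no interior maximum and $u-(1+\delta)u^\varepsilon$ has no interior minimum. Hence on $\bar B_4$ both $u-(1-\delta)u^\varepsilon$ and $(1+\delta)u^\varepsilon-u$ are at most $\delta\max_{\partial B_4}|u|+o(1)$. Let $\varepsilon\to0$ and then $\delta\to0$.
\end{proof}

\subsection{Moduli of continuity}
A modulus is subadditive, and $\omega(r)/r$ is nonincreasing. In particular $\omega(Cr)\leq C\omega(r)$ for $C\geq1$, and $\omega(r)\geq\omega(1)r$ for $r\leq1$. For $K>0$ consider
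\begin{equation}\label{ode}
\rho'=\frac\rho q+K\omega(\rho),\qquad \rho\geq0.
\end{equation}
A dilation of $q$ reduces this to the case $K=1$, so (U) may be stated with any $K$. If $\rho$ solves \eqref{ode} and $\mu=\rho/q$, then $q\mu'=K\omega(\rho)\geq0$. Thus $\rho$, $\mu$ and $\rho'=\mu+K\omega(\rho)$ are nondecreasing. In particular, every solution is convex.

\begin{lem}\label{barrier}
Assume {\rm(U)}. For all $K,q_1,\gamma>0$ there is a convex $\rho\in C^1([0,q_1])$ that solves \eqref{ode} on $(0,q_1]$ and satisfies $\rho(0)=0$ and $0<\rho'\leq\gamma$ on $[0,q_1]$.
\end{lem}

\begin{proof}
Choose $r_0>0$ with $r_0/q_1+K\omega(r_0)\leq\gamma$, and solve \eqref{ode} backwards from $\rho(q_1)=r_0$. If $\rho$ reached zero at a positive $q$, its extension by zero would contradict (U). So $\rho>0$ on $(0,q_1]$. By (U) again, $\mu(0+)>0$. Hence $\rho$ extends to a $C^1$ function with $\rho(0)=0$ and $\mu(0+)=\rho'(0)\leq\rho'\leq\rho'(q_1)\leq\gamma$.
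\end{proof}

\begin{lem}\label{osgood}
Condition {\rm(U)} implies $\int_0^1dr/\omega(r)=\infty$. The converse holds if $\int_0^r\omega(s)\,ds/s\leq C\omega(r)$ for $0<r\leq1$.
\end{lem}

\begin{proof}
Take $K=1$. Suppose that the integral converges, and choose $r_0>0$ with $\int_0^{r_0}dr/\omega<1$. Since $\rho'\geq\omega(\rho)$, the backward solution from $\rho(1)=r_0$ reaches zero at a positive $q$. So (U) fails.

For the converse, let $\rho$ be a solution with $\mu(0+)=0$. As long as $\rho(q)\leq1$,
\[
\mu(q)=\int_0^q\omega(s\mu(s))\frac{ds}s\leq\int_0^q\omega(s\mu(q))\frac{ds}s\leq C\omega(\rho(q)).
\]
Thus $\rho'\leq(C+1)\omega(\rho)$ there. If $0<\rho(q)\leq1$ for some $q$, it follows that $\int_0^{\rho(q)}dr/\omega\leq(C+1)q$. This contradicts Osgood's condition.
\end{proof}

\section{Three-point inequality}\label{sec:3}

In this section $u\in C^2(\bar B_1)$ is admissible, and $\psi=F(D^2u)$ satisfies $0<\psi_0\leq\psi\leq\psi_1$. For $\xi\in\mathbb R^n$ we write $\xi=\xi_1e_1+\xi'$ with $\xi'\perp e_1$.

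We first need a gradient bound that does not involve derivatives of $\psi$; for $C^1$ right-hand sides see Chen \cite{Chen}. It follows from Lemma \ref{key} by the two-point method of \cite{IL}.

\begin{lem}\label{grad}
Let $m=\osc_{B_1}u$. Then
\[
|Du(0)|\leq T:=\frac1{c_0}\Big(8m+\frac{\psi_1}{F(I)}\Big).
\]
\end{lem}

\begin{proof}
On the set where $|z|\leq\frac12$ and $r=|y-z|\leq\frac12$, consider
\[
Z(y,z)=u(y)-u(z)-T\Big(r-\frac{r^2}2\Big)-4m|z|^2.
\]
It suffices to show that $Z\leq0$ and then to take $z=0$, $y\to0$. Suppose that $Z$ has a positive maximum. Since $3T/8\geq m$, we have $|z|<\frac12$ and $0<r<\frac12$ there. Rotate the coordinates so that $y-z=re_1$, and let $A=D^2u(z)$, $B=D^2u(y)$.

Moving $y$ along $e_1$ gives $B_{11}\leq-T$. Moving $(y,z)$ in the direction $(\xi',\xi)$ gives
\[
B(\xi',\xi')-A(\xi,\xi)+T\xi_1^2-8m|\xi|^2\leq0.
\]
In particular $\diag(0,B')\leq A+8mI$. By \eqref{pinch}, Lemma \ref{key} applies with $X=B'$, $a=-T$, $b=0$ and $h=F(B)>0$. It yields $c_0T<8m+\psi_1/F(I)$, a contradiction.
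\end{proof}

The next lemma reduces the Hessian estimate to an ordinary differential inequality. Put
\[
C_1=\frac{8}{c_0\psi_0^2}\Big(20+\frac1{F(I)}\Big).
\]

\begin{lem}\label{three}
Suppose that $|Du|\leq L$ and $|\psi(x)-\psi(\bar x)|\leq\eta(|x-\bar x|)$ in $\bar B_1$, where $L>0$ and $\eta$ is nondecreasing. Let $\rho\in C^1([0,2L])$ be convex, with $\rho(0)=0$, $0<\rho'\leq(4L+\psi_1)^{-1}$, and
\begin{equation}\label{odi}
\rho'-\frac{\rho}{q}\geq C_1\big(L\rho+\eta(\rho)\big)\qquad\text{for }0<q\leq2L.
\end{equation}
Then $D^2u(0)\leq\dfrac{2}{\rho'(0)}I$.
\end{lem}

\begin{proof}
Let $r_0=\rho(2L)\leq\frac12$, and let $\Theta:[0,r_0]\to[0,2L]$ be the inverse of $\rho$. It is concave and $C^1$, with $\Theta'\geq\psi_1$. Inequality \eqref{odi} becomes
\begin{equation}\label{theta}
\frac1{\Theta'(r)}-\frac r{\Theta(r)}\geq C_1\big(Lr+\eta(r)\big).
\end{equation}
For $|x|\leq\frac12$, $|e|=1$, $0\leq r\leq r_0$ and $0\leq t\leq1$, set
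\[
y=x+(1-t)re,\qquad z=x-tre,
\]
so that $x=ty+(1-t)z$. Define
\[
Z=tu(y)+(1-t)u(z)-u(x)-t(1-t)r\big(\Theta(r)+8L|x|^2\big).
\]
We claim that $Z\leq0$. Taking $x=0$, $t=\frac12$ and $r\to0$ then gives $u_{ee}(0)\leq2\Theta'(0)$, which is the assertion.

Suppose that $Z$ has a positive maximum $Z_0$. Since
\[
tu(y)+(1-t)u(z)-u(x)\leq2Lt(1-t)r,
\]
at a maximum point we have $0<t<1$, $0<r<r_0$ and $|x|<\frac12$. Rotate the coordinates so that $e=e_1$ at this point, and put
\begin{gather*}
A=D^2u(x),\qquad X=t\,(D^2u(y))'+(1-t)\,(D^2u(z))',\\
a=2\Theta'(r),\qquad b=\frac{2\Theta(r)}r,\qquad h=t\psi(y)+(1-t)\psi(z).
\end{gather*}
Then $\psi_0\leq h\leq a\leq b$.

\smallskip
\noindent\textit{Step 1. Moving the end points.}
Fix $x$ and $e$, and use $r_1=(1-t)r$ and $r_2=tr$ as variables. The function
\[
\begin{aligned}
r(Z-Z_0)={}&r_2u(x+r_1e)+r_1u(x-r_2e)-(r_1+r_2)(u(x)+Z_0)\\
&-r_1r_2\big(\Theta(r_1+r_2)+8L|x|^2\big)
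\end{aligned}
\]
is nonpositive and vanishes at the maximum point. Since $\Theta$ is concave, this remains true when $\Theta$ is replaced by its tangent line at $r$. Taking second derivatives in $r_1$ and in $r_2$, we find
\[
u_{11}(y)\leq a,\qquad u_{11}(z)\leq a.
\]
By \eqref{pinch} and the concavity of $F$,
\begin{equation}\label{ends}
\diag(a,X)\in\Gamma_k,\qquad F(\diag(a,X))\geq h.
\end{equation}

\smallskip
\noindent\textit{Step 2. Moving the middle point.}
The first variation of $Z$ with respect to $e$ gives
\begin{equation}\label{rot}
(Du(y)-Du(z))\cdot\xi'=0\qquad\text{for all }\xi'\perp e_1.
\end{equation}
Now fix $e$ and $r$, and replace $(x,t)$ by $(x+s\xi,\ t+s\xi_1/r)$. Then $y$ and $z$ become $y+s\xi'$ and $z+s\xi'$. The second derivative of $Z$ at $s=0$ is nonpositive, so
\[
\begin{aligned}
0\geq{}&X(\xi',\xi')+\frac{2\xi_1}r(Du(y)-Du(z))\cdot\xi'-A(\xi,\xi)+b\,\xi_1^2\\
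&+\frac{16L|x|^2}r\xi_1^2-32L(1-2t)\,\xi_1\,(x\cdot\xi)-16Lt(1-t)r|\xi|^2.
\end{aligned}
\]
The second term vanishes by \eqref{rot}. The last line is at least $-20Lr|\xi|^2$, because $t(1-t)\leq\frac14$ and
\[
32L|\xi_1||x||\xi|\leq\frac{16L|x|^2}r\xi_1^2+16Lr|\xi|^2.
\]
Therefore
\begin{equation}\label{middle}
\diag(b,X)\leq A+20Lr\,I.
\end{equation}

\smallskip
\noindent\textit{Step 3. Comparison.}
By \eqref{ends} and \eqref{middle}, Lemma \ref{key} applies with $\delta=20Lr$. We have $F(A)-h=\psi(x)-h\leq\eta(r)$, and $h+s\leq2s$ for $s\geq a$. Hence
\[
\frac{c_0\psi_0^2}{8}\Big(\frac1{\Theta'(r)}-\frac r{\Theta(r)}\Big)
=\frac{c_0\psi_0^2}4\Big(\frac1a-\frac1b\Big)
\leq c_0\int_a^b\frac{h^2\,ds}{(h+s)^2}
\leq20Lr+\frac{\eta(r)}{F(I)}.
\]
Since $Lr>0$, this contradicts \eqref{theta} and the choice of $C_1$.
\end{proof}

\section{Interior estimates}\label{sec:4}

Let $u$ be a viscosity solution of \eqref{eq} in $B_5$ with $|u|\leq M$, and assume \eqref{data}. In this section $C$, $C_2$ and $C_3$ depend only on $n$, $f_0$ and $f_1$. Set
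\[
\psi(x)=f(x,u(x))^{\frac1{k-l}},\qquad \psi_0=f_0^{\frac1{k-l}},\qquad\psi_1=f_1^{\frac1{k-l}},
\]
and let $u^\varepsilon$ be given by Lemma \ref{approx}. For small $\varepsilon$ we have $\osc u^\varepsilon\leq3M$. Since $M\geq1$, Lemma \ref{grad} gives
\[
|Du^\varepsilon|\leq L:=C_2M\qquad\text{in }\bar B_3.
\]
So $u$ is $L$-Lipschitz in $\bar B_3$. By \eqref{data}, $\psi$ has modulus of continuity $\eta=C_3N\omega$ in $\bar B_3$, and so does $\psi^\varepsilon$ in $\bar B_2$.

Suppose that $\rho$ satisfies the hypotheses of Lemma \ref{three} for these $L$ and $\eta$. Apply that lemma to $u^\varepsilon$ on $B_1(x_0)$ for each $x_0\in B_1$. Since $\Delta u^\varepsilon>0$, the upper bound for $D^2u^\varepsilon$ implies a lower bound. Letting $\varepsilon\to0$, we obtain $u\in C^{1,1}(B_1)$ and
\begin{equation}\label{reduce}
\|D^2u^\varepsilon\|_{L^\infty(B_1)}\leq\frac{C}{\rho'(0)},\qquad
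\|D^2u\|_{L^\infty(B_1)}\leq\frac{C}{\rho'(0)}.
\end{equation}
It remains to choose $\rho$.

\begin{proof}[Proof of Theorem \ref{thm main}, {\rm(b)} implies {\rm(a)}]
Take $\rho$ from Lemma \ref{barrier} with
\[
K=C_1\Big(\frac L{\omega(1)}+C_3N\Big),\qquad q_1=2L,\qquad\gamma=\frac1{4L+\psi_1}.
\]
Then $\rho\leq\frac12$, so $\rho\leq\omega(\rho)/\omega(1)$ and \eqref{odi} holds. The function $\rho$ depends only on $n,f_0,f_1,M,N$ and $\omega$. Thus \eqref{reduce} proves \eqref{general}. Statement (a) follows by applying \eqref{general} to $R^{-2}u(x_0+Rx)$ for $x_0\in\Omega$ and small $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lip}]
Let $K=C_1(L+C_3N)$ and
\[
\rho(q)=\frac{e^{-4KL}}{4L+\psi_1}\,q\,e^{Kq},\qquad0\leq q\leq2L.
\]
This function is convex and satisfies $\rho'-\rho/q=K\rho$, which is \eqref{odi}. Since $(1+Kq)e^{Kq}\leq e^{4KL}$, we also have $0<\rho'\leq(4L+\psi_1)^{-1}$. By \eqref{reduce},
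\[
\|D^2u\|_{L^\infty(B_1)}\leq C(4L+\psi_1)e^{4KL}\leq\exp\big(CM(M+N)\big).
\]

By \eqref{reduce} and the bound $\psi^\varepsilon\geq\psi_0$, the matrices $D^2u^\varepsilon(x)$, $x\in B_1$, lie in a fixed compact set $\mathcal K\subset\Gamma_k$. The operator
\[
\tilde F(A)=\min_{B\in\mathcal K}\sum_{i,j}\frac{\partial F}{\partial B_{ij}}(B)A_{ij}
\]
is concave and uniformly elliptic, and it agrees with $F$ on $\mathcal K$. The functions $\psi^\varepsilon$ are uniformly Lipschitz. The interior estimates of Evans--Krylov and Caffarelli for concave uniformly elliptic equations with H\"older right-hand side \cite[Theorems 6.6 and 8.1]{CC} therefore bound $u^\varepsilon$ in $C^{2,\alpha_0}(B_{1/2})$ for some $\alpha_0>0$. So $u$ is a classical admissible solution in $B_{1/2}$.

Locally, the difference quotients of $u$ solve linear uniformly elliptic equations with uniformly H\"older coefficients and uniformly bounded right-hand sides. The linear $W^{2,p}$ estimates give $u\in W^{3,p}_{\rm loc}(B_{1/2})$ for all $p<\infty$. After rescaling, the same holds near every point of $B_5$. Hence $u\in C^{2,\alpha}_{\rm loc}(B_5)$ for every $\alpha<1$.
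\end{proof}

\section{Singular solutions}\label{sec:5}

Now let $1\leq l<k\leq n$. If $Y$ is a symmetric $2\times2$ matrix, extended by zero to size $n$, then for $j\geq1$,
\begin{equation}\label{expand}
\sigma_j(I+Y)=\binom{n-1}{j-1}\Big(\frac nj+\tr Y+\frac{j-1}{n-1}\det Y\Big),
\end{equation}
where $\det Y$ is the $2\times2$ determinant. In particular, for $\zeta>0$,
\begin{equation}\label{oned}
\frac{\sigma_k}{\sigma_l}\Big(1+\frac1\zeta,1,\dots,1\Big)=f_*\,\frac{1+n\zeta/k}{1+n\zeta/l}<f_*,\qquad
f_*:=\binom{n-1}{k-1}\Big/\binom{n-1}{l-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm main}, {\rm(a)} implies {\rm(b)}]
For $k-l\geq3$, Lu \cite[Section 7]{Lu} constructed a convex viscosity solution that is not $C^{1,1}_{\rm loc}$ and has a smooth positive right-hand side. Smooth functions belong to $C^{0,\omega}_{\rm loc}$, so (a) forces $k-l\leq2$.

Suppose now that (U) fails. We construct a singular convex solution. By \eqref{expand}, a quadratic shift turns $\sigma_k/\sigma_l=f_*$ into a two-dimensional Monge--Amp\`ere equation; compare \cite{LS}. The partial Legendre transform turns the latter into Laplace's equation. We therefore start from an almost harmonic function with a degenerate Hessian.

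\smallskip
\noindent\textit{Step 1. The profile.}
Let $\rho_*$ be a nontrivial solution as in (U). Put $q_0=\inf\{q:\rho_*(q)>0\}$ and $\rho(q)=\rho_*(q_0+q)$. For small $q\geq0$ the function $\rho$ is convex and $C^1$, it is positive for $q>0$, and $\rho(0)=\rho'(0)=0$. Set
\[
\mu(q)=\frac{\rho(q)}q,\qquad w(q)=\omega(\rho(|q|)).
\]
For small $q>0$ both functions are positive and nondecreasing, and they tend to $0$ as $q\to0$. The convexity of $\rho$ and the equation for $\rho_*$ give
\begin{equation}\label{profile}
\rho'\leq\mu+w,\qquad 0\leq q\mu'\leq w.
\end{equation}

\smallskip
\noindent\textit{Step 2. An almost harmonic function.}
For $(p,y)$ near the origin of $\mathbb R^2$, let
\[
R=\sqrt{p^2+y^2},\qquad q=|p|+|y|=\max_\pm|p\pm y|,
\]
so that $R\leq q\leq\sqrt2R$. Fix $0\leq\chi\in C_c^\infty((\frac12,1))$ with integral one, and let
\[
m(R)=\int\mu(s)\,\chi(s/R)\,\frac{ds}R.
\]
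By \eqref{profile}, the oscillation of $\mu$ on $[R/2,q]$ is at most $2w(q)$. The $R$-derivatives of the kernel $R^{-1}\chi(s/R)$ have integral zero. Hence
\[
|m(R)-\mu(q)|+\sum_{j=1}^3R^j|m^{(j)}(R)|\leq Cw(q).
\]
It follows that $V=\frac12(p^2-y^2)m(R)$ is $C^2$, and that away from the origin
\begin{equation}\label{V}
\begin{gathered}
D^2V=m\,\diag(1,-1)+E,\\
|m-\mu(q)|+|E|+q|\nabla E|+q|\nabla m|\leq C_4w(q),
\end{gathered}
\end{equation}
where $\nabla$ is the gradient in $(p,y)$. Let $W''=w$ with $W(0)=W'(0)=0$, and define
\[
U(p,y)=V(p,y)+(C_4+1)\big(W(p+y)+W(p-y)\big).
\]
Then $U$ is $C^2$ and even in $p$, and $U$, $DU$ and $D^2U$ vanish at the origin. Since $w(q)\leq w(p+y)+w(p-y)\leq2w(q)$, \eqref{V} gives
\begin{equation}\label{U}
U_{pp}\geq\mu(q)+w(q),\qquad|\Delta U|\leq Cw(q).
\end{equation}

\smallskip
\noindent\textit{Step 3. The solution.}
We work in a small square centered at the origin, on which $|D^2U|$ is as small as we wish. The function $U_p$ is odd and strictly increasing in $p$. So
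\[
(p,y)\longmapsto(x_1,x_2)=(U_p(p,y),y)
\]
is a homeomorphism onto a neighborhood of the origin, and a $C^1$ diffeomorphism away from the origin. Let $\mathcal D$ be a disc centered at the origin in its image, and define $v=x_1p-U(p,y)$ on $\mathcal D$. Then $v\in C^1(\mathcal D)$, with $Dv=(p,-U_y)$. Away from the origin $v$ is $C^2$, and
\[
D^2v=\frac1{U_{pp}}\begin{pmatrix}1&-U_{py}\\-U_{py}&U_{py}^2\end{pmatrix}-\begin{pmatrix}0&0\\0&U_{yy}\end{pmatrix}.
\]
Thus $\Delta v=(1-\det D^2U)/U_{pp}$ and $\det D^2v=-U_{yy}/U_{pp}$. On $\mathcal D\times\mathbb R^{n-2}$ put
\[
u(x)=\frac{|x|^2}2+\beta v(x_1,x_2),\qquad\beta=\sqrt{\frac{n(n-1)}{kl}}.
\]
Off the set $\Sigma=\{x_1=x_2=0\}$ we have $D^2u\geq\frac12I$. Since $\Sigma$ has codimension two and $u$ is continuous, $u$ is convex. Also $u_{11}\to\infty$ at $\Sigma$, so $u\notin C^{1,1}_{\rm loc}$.

By \eqref{expand}, $U_{pp}\,\sigma_j(D^2u)=\binom{n-1}{j-1}H_j$ off $\Sigma$, where
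\[
H_j=\beta(1-\det D^2U)+\frac njU_{pp}-\frac{j-1}{n-1}\beta^2U_{yy}\geq\frac\beta2.
\]
The choice of $\beta$ gives $H_k-H_l=-\frac{n(k-l)}{kl}\Delta U$. So off $\Sigma$, $u$ solves \eqref{eq} with
\begin{equation}\label{f}
f=f_*\frac{H_k}{H_l}=f_*\Big(1-\frac{n(k-l)}{kl}\,\frac{\Delta U}{H_l}\Big).
\end{equation}
This function is positive and continuous, and it equals $f_*$ on $\Sigma$.

We check the equation in the viscosity sense at a point of $\Sigma$. Since $v(x_1,0)/x_1^2\to\infty$ as $x_1\to0$, no $C^2$ function touches $u$ from above there. Suppose that $\varphi$ touches $u$ from below and that $B=D^2\varphi\in\Gamma_k$ at the contact point. Since $v(0,x_2)=-U(0,x_2)=o(x_2^2)$, we have $B'\leq I$. By \eqref{pinch}, $F(B)\leq F(\diag(a,I))$ for large $a$. Then \eqref{oned} gives $\frac{\sigma_k}{\sigma_l}(B)\leq f_*$. Hence $u$ is a viscosity solution.

\smallskip
\noindent\textit{Step 4. The modulus of $f$.}
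Regard all quantities as functions of $x\in\mathcal D$. By \eqref{U} and the boundedness of $D^2U$, away from the origin we have
\begin{equation}\label{jac}
|D_xp|+|D_xy|\leq\frac C{U_{pp}}\leq\frac C{\mu(q)+w(q)}.
\end{equation}
By \eqref{profile}, $\rho'(|p\pm y|)\leq\mu(q)+w(q)$. So the two functions $\rho(|p\pm y|)$ are Lipschitz in $x$, and so is their maximum $r:=\rho(q)$. Consequently the functions $w(p\pm y)$ have modulus $C\omega$ in $x$. Moreover, \eqref{V}, \eqref{U}, \eqref{f} and \eqref{jac} give
\begin{equation}\label{two bounds}
|D_xE|+|D_xm|\leq\frac{Cw(q)}{q\mu(q)}=C\frac{\omega(r)}r,\qquad|f-f_*|\leq C\omega(r).
\end{equation}

Take $x,\bar x\in\mathcal D$ with $d=|x-\bar x|>0$. Suppose first that $r\geq d$ on the segment joining them. Then $\omega(r)/r\leq\omega(d)/d$ there, so $E$ and $m$ change by at most $C\omega(d)$ between $x$ and $\bar x$. The same then holds for $D^2U$, and hence for $f$ by \eqref{f}. Otherwise $r<d$ somewhere on the segment. Since $r$ is Lipschitz, $r\leq Cd$ at both $x$ and $\bar x$, and the second bound in \eqref{two bounds} applies. In both cases
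\[
|f(x)-f(\bar x)|\leq C\omega(d).
\]
Thus $f\in C^{0,\omega}$, and (a) fails.
\end{proof}

We close with two one-dimensional examples, modeled on that of Ji and Liang \cite{JL}.

\begin{rem}[The exponent]
Let $M,N\geq1$ and $u=\frac12|x|^2+g(x_1)$, where
\[
g(0)=g'(0)=0,\qquad g''=\frac1\zeta,\qquad\zeta=e^{-MN}+N|x_1|.
\]
In $B_5$ we have $|g'|\leq N^{-1}\log(1+5Ne^{MN})\leq M+2$, so $|u|\leq28M$. By \eqref{oned}, the convex $C^2$ function $u$ solves \eqref{eq} with $\frac lkf_*\leq f(x)\leq f_*$ and $|Df|\leq nf_*N$. However, $u_{11}(0)>e^{MN}$. This proves the assertion in Remark \ref{rem sharp}.
\end{rem}

\begin{rem}[Dependence on the gradient]
Let $u=\frac12|x|^2+\frac34|x_1|^{4/3}$ and $\tau=x_1^{1/3}$. Then $u_1=\tau+\tau^3$, so $\tau$ is a smooth function of $u_1$. By \eqref{oned} with $\zeta=3\tau^2$, $u$ solves $\frac{\sigma_k}{\sigma_l}(D^2u)=f(Du)$ for $x_1\neq0$, with $f$ smooth and positive. The argument of Step 3 shows that it is a viscosity solution across $\{x_1=0\}$. Hence, for $l\geq1$, the theorems do not extend to general smooth $f(x,u,Du)$.
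\end{rem}

\begin{thebibliography}{99}

\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985), 261--301.

\bibitem{Chen} C. Chen, \emph{The interior gradient estimate of Hessian quotient equations}, J. Differential Equations 259 (2015), 1014--1023.

\bibitem{CZZ} R. Chen, X. Zhou and R. Zhu, \emph{Interior $C^{2,\alpha}$ regularity for the quadratic Hessian equation}, arXiv:2608.29484.

\bibitem{DZ} W. Dong and R. Zhang, \emph{Interior Hessian estimates for Hessian quotient equations}, arXiv:2608.19087.

\bibitem{Heinz} E. Heinz, \emph{On elliptic Monge--Amp\`ere equations and Weyl's embedding problem}, J. Analyse Math. 7 (1959), 1--52.

\bibitem{HLT} J.-Y. Hung, J. Liu and N. Trudinger, \emph{A new approach to interior estimates for fully nonlinear elliptic equations}, arXiv:2610.15457.

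\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{JL} K. Ji and L. Liang, \emph{Interior Hessian estimates for semi-convex solutions of the $\sigma_2/\sigma_1$ equation with Lipschitz right-hand sides}, arXiv:2608.24530.

\bibitem{JS} H. Jiao and Z. Sui, \emph{Interior Hessian estimates for Hessian quotient equations in dimension three}, arXiv:2602.14064.

\bibitem{Kor} N. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983), 603--614.

\bibitem{LW1} Z. Li and K. Wu, \emph{A concavity inequality and interior $C^2$ estimate for Hessian quotient equations}, arXiv:2608.17405.

\bibitem{LW2} Z. Li and K. Wu, \emph{Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.

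\bibitem{LW3} Z. Li and K. Wu, \emph{Interior Hessian estimates for $k$-convex solutions of Hessian quotient equations}, arXiv:2610.18252.

\bibitem{Lu} S. Lu, \emph{Interior $C^2$ estimate for Hessian quotient equation in general dimension}, Ann. PDE 11 (2025).

\bibitem{LS} S. Lu and M. Sroka, \emph{On Liouville's theorem for the Hessian quotient equation $\sigma_2/\sigma_1$}, arXiv:2602.14946.

\bibitem{LT} S. Lu and Y.-L. Tsai, \emph{A note on interior $C^2$ estimate for general Hessian quotient equation}, 2026.

\bibitem{MY} X. Mei and J. Yan, \emph{Interior $C^2$ estimate for semi-convex solutions to a class of Hessian quotient equations in arbitrary dimensions}, arXiv:2604.23349.

\bibitem{Pog} A. V. Pogorelov, \emph{The Minkowski multidimensional problem}, Winston, Washington, 1978.

\bibitem{QY} G. Qiu and J. Yan, \emph{Interior estimates for Hessian quotient equations}, arXiv:2609.24549.

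\bibitem{SY} R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. 201 (2025), 489--513.

\bibitem{Tru} N. Trudinger, \emph{On the Dirichlet problem for Hessian equations}, Acta Math. 175 (1995), 151--164.

\bibitem{Tsai} Y.-L. Tsai, \emph{A concavity inequality for Hessian quotient equations}, arXiv:2608.16383.

\bibitem{Urbas} J. Urbas, \emph{On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. 39 (1990), 355--382.

\bibitem{WY} M. Warren and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. 62 (2009), 305--321.

\bibitem{Wu} K. Wu, \emph{Interior Hessian estimates for $k$-convex solutions of Hessian quotient equations with $2k>n$}, arXiv:2609.23006.

\bibitem{Zhou} X. Zhou, \emph{Notes on generalized special Lagrangian equation}, Calc. Var. Partial Differential Equations 63 (2024).

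\end{thebibliography}

\end{document}
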